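# The Borel Lagrangian of a hyperspherical variety and relative Langlands duality

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a connected complex reductive group, with Borel subgroup $B$, maximal torus $T\subset B$, Weyl group $W$, and $\mathfrak n=[\mathfrak b,\mathfrak b]$. Identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form that is rational and positive definite on cocharacters. This also identifies $\mathfrak t$ with the Cartan subalgebra of the dual group $G^\vee$.

All subspaces of $\mathfrak t$ are assumed rational. A point of a subspace is *general* if it lies in no smaller subspace. We write $S$ for the subtorus with Lie algebra $\mathfrak s$.

For a smooth irreducible symplectic Hamiltonian $G$-variety $M$ with moment map $\mu$, put
$$\Lambda_M^\lambda=\mu^{-1}(\lambda+\mathfrak n)\quad(\lambda\in\mathfrak t),\qquad \Lambda_M=\Lambda_M^0 .$$
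If $M=T^*X$ with $X$ spherical, $\Lambda_M$ is the union of the conormal bundles of the $B$-orbits. For the hyperspherical varieties of [BZSV], Finkelberg, Ginzburg and Travkin conjectured [FGT, Conjecture 1.1.1]:

* **(a)** $\Lambda_M$ is Lagrangian.
* **(b)** If $M$ and $M^\vee$ are dual, then $\Lambda_M$ and $\Lambda_{M^\vee}$ have the same number of irreducible components.

**Previous results.** Part (a) is known for twisted cotangent bundles. Both parts are checked case by case in [FGT] for equivariant slices and basic classical Lie superalgebras. Shtotland [Sh] treats $GL_{2n}/Sp_{2n}$. Kapon and Shtotland [KaSh] prove a $W$-equivariant form of (b) for two families. They also conjecture a rank-reversing bijection of Borel orbits when both sides are cotangent bundles. Braverman, Finkelberg and Travkin [BFT] obtain the $W$-equivariant form for a number of polarized S-dual pairs, assuming the local categorical conjecture of [BZSV]. I know of no earlier general result on either part.

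**New results.** The first theorem proves (a) in greater generality.

**Theorem 1.** If $M$ is affine and coisotropic, every irreducible component of every $\Lambda^\lambda_M$ is Lagrangian.

For a subspace $\mathfrak a\subset\mathfrak t$, let $\mathfrak s=\mathfrak a^\perp$. Let $\kappa_M(\mathfrak a)$ be the number of $T$-orbits in $M^S\cap\mu^{-1}(\nu)$ for general $\nu\in\mathfrak a$.

**Theorem 2.** If $M$ is hyperspherical, or more generally a model in the sense of §2, then
$$\sum_i\dim H_c^{\dim M-i}(\Lambda^\lambda_M,\mathbb Q)\,t^i=\sum_{\mathfrak a\ni\lambda}\kappa_M(\mathfrak a)(1+t)^{\dim\mathfrak a}.$$
In particular, $\#\operatorname{Irr}\Lambda_M=\sum_{\mathfrak a}\kappa_M(\mathfrak a)$.

For $\mathbb C^8\otimes\mathbb C^2$ under $Spin_7\times SL_2$ this gives $1+8$ components. For $\mathbb C^7\otimes\mathbb C^2$ under $G_2\times SL_2$ it gives $1+6$. Both agree with [FGT].

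**Theorem 3.** Let $X$ be a smooth affine spherical variety with $T^*X$ hyperspherical. Suppose its S-dual $N$ is an anomaly-free hyperspherical $G^\vee$-variety. Then $\kappa_{T^*X}(\mathfrak a)=\kappa_N(\mathfrak a^\perp)$ for all $\mathfrak a$. Hence (b) holds, and
$$\sum_i\dim H_c^{\dim N-i}(\Lambda_N)\,t^i=\sum_{O\in B\backslash X}(1+t)^{\operatorname{rk}G-\operatorname{rk}O}.$$
If $N=T^*X^\vee$, there is a bijection $B\backslash X\to B^\vee\backslash X^\vee$ taking rank $j$ to rank $\operatorname{rk}G-j$.

**Scope.** The S-dual is the one defined in [BFN2, Na], and no categorical conjecture is assumed. Its agreement with the combinatorial recipe of [BZSV, §4] is a separate conjecture, which I do not prove. For twisted or non-polarized pairs, Theorem 4 reduces (b) to explicit conditions that I do not verify in general. I do not construct a distinguished or $W$-equivariant bijection.

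**Method.** Timashev and Zhgoon [TZ] show that nullcones are isotropic. Their nullcone argument gives Theorem 1. For the other theorems we pass to the normal bundles of all closed orbits in all torus-fixed loci. Losev's slice theorem says that this step, which resembles the contraction in [TZ] to the normal bundle of an invariant Lagrangian, loses nothing locally. The resulting varieties compute the Morse groups of the Borel moment map. They also form a graph, which duality turns upside down. This graph is modelled on Knop's analysis of Borel orbits [Kn] and on Cayley transforms in Vogan duality.

## 2. Models

For $\mathfrak p\subset\mathfrak t$, let $n(\mathfrak p)$ be the number of positive roots in $\mathfrak p$, and put $b(\mathfrak p)=n(\mathfrak p)+\dim\mathfrak p$. Let $G[\mathfrak p]$ be the connected reductive subgroup with Cartan subalgebra $\mathfrak p$ and the roots lying in $\mathfrak p$. Put $G_S=Z_G(S)$, with Weyl group $W_S$.

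Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, possibly zero. Let $H$ be a reductive subgroup centralizing it, and $V$ a symplectic $H$-module. With $U=\mathfrak g_f\cap\mathfrak h^\perp$, put
$$M(G;H,e,V)=G\times^H(U\oplus V),\qquad \mu[g,u,v]=\operatorname{Ad}_g(e+u+\mu_V(v)).$$
This is a Hamiltonian variety of dimension
$$\dim G+\dim\mathfrak g_e-2\dim H+\dim V. \tag{1}$$
It has a commuting $\mathbb C^*$-action that scales $\mu$ with weight 2 and contracts $M/\!/G$ to a point [Lo3, §2]. We call it a *model* if it is coisotropic. Every hyperspherical variety is a model [BZSV, Theorem 3.6.1].

Grade $\mathfrak g$ by $h$, and put $R=H\exp\mathfrak g_{<0}$. The isomorphism $\exp\mathfrak g_{<0}\times(e+\mathfrak g_f)\cong e+\mathfrak g_{\le1}$ of [GG, Lemma 2.1] gives
$$M=G\times^RY,\qquad Y\subset(e+\mathfrak g_{\le1})\times V,\qquad\mu[g,y,v]=\operatorname{Ad}_gy. \tag{2}$$
The equation defining $Y$ involves only $v$ and the components of $y$ in $\mathfrak g_1$ and $\mathfrak h$. So $Y$ is stable under translation by $\mathfrak r^\perp$.

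We use three theorems of Losev.

* **(F1)** [Lo2, §1.2] For affine $M$, the map $M/\!/G\to\mathfrak t/W$ is equidimensional, and $\mathbb C(M)^G=\operatorname{Frac}\mathbb C[M]^G$. Thus $M$ is coisotropic exactly when this map has finite fibres.
* **(F2)** [Lo2, Theorem 1.2.7] For a model, $M/\!/G=\mathfrak a_M/W_M$ over $\mathfrak t/W$. Here $\mathfrak a_M\subset\mathfrak t$ is a subspace, and $W_M$ is induced by elements of $W$.
* **(F3)** [Lo1] Suppose $M$ is affine, $Gx$ is closed, and $\mu(x)$ has Jordan decomposition $\lambda+e_x$ with $\lambda\in\mathfrak t$. Put $L=Z_G(\lambda)$. There is a *slice* $M_x=M(L;G_x,e_x,V_x)$ such that a saturated analytic neighbourhood of $Gx$ is isomorphic to one of the base orbit in $G\times^LM_x$. The moment map becomes $[g,y]\mapsto\operatorname{Ad}_g(\lambda+\mu_x(y))$.

Let $M$ be a model. Coisotropy gives $\dim M=\dim\overline{\mu(M)}+\dim M/\!/G$. So $\dim M\le2b(\mathfrak t)$, with equality exactly when $\mathfrak a_M=\mathfrak t$. In that case we call $M$ *full*. We call $M$ *pointed* if $M^T\neq\emptyset$, that is, if $\operatorname{rk}H=\operatorname{rk}G$. The module $V$ has no zero weight, since otherwise $\mu^{-1}(Ge)$ would contain infinitely many closed orbits.

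After conjugating $(H,e,V)$, each component of $M^S$ has the form $M(G_S;Z_H(S),e,V^S)$. It is a model, because $M^S/\!/G_S\to M/\!/G$ is finite [Lu]. The formula for $\mu$ shows that $\mu(M^S)\perp\mathfrak s$.

Slices are models by (F1). Suppose $\lambda$ is general in $\mathfrak a$. Applying the last orthogonality to a maximal torus of $G_x$ gives
$$\mathfrak g_x\subset\mathfrak g[\mathfrak a^\perp],\qquad M_x=\mathfrak a\times M_x',\qquad M'_x=\mu_x^{-1}(\mathfrak g[\mathfrak a^\perp]). \tag{3}$$

For $\mathfrak s\perp\mathfrak a$, define
$$\mathcal K(\mathfrak s,\mathfrak a)=\{\text{morphisms }\mathfrak a\to M^S/\!/G_S\text{ over }\mathfrak t/W_S\}.$$
By (F2), evaluation at a general $\lambda\in\mathfrak a$ identifies this set with the fibre over $\lambda$. Indeed, a rational linear map on $\mathfrak a$ is determined by its value at $\lambda$.

If $\mathfrak s=\mathfrak a^\perp$, the slices of $M^S$ over $\lambda$ have group $T$, stabilizer algebra $\mathfrak s$, and $V_x=0$. Each contributes one $T$-orbit to $\mu^{-1}(\lambda)$. So $\kappa_M(\mathfrak a)=\#\mathcal K(\mathfrak a^\perp,\mathfrak a)$ is well defined. It vanishes for all but finitely many $\mathfrak a$, since $T$ has finitely many stabilizers on $M$.

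## 3. Proof of Theorem 1

The variety $\Lambda=\Lambda_M^\lambda$ is coisotropic [CG, Theorem 1.5.7]. We prove isotropy by adapting [TZ, Proposition 5].

Let $x\in\Lambda$, and let $O$ be the closed orbit in $\overline{Gx}$. By (F1), only finitely many $O$ occur. Each $O\cap\Lambda$ is isotropic. Indeed, $\omega|_O$ is pulled back from the coadjoint orbit $\mu(O)$, in which $\mu(O)\cap(\lambda+\mathfrak n)$ is isotropic [CG, Theorem 3.3.7].

By the Hilbert–Mumford criterion, some cocharacter $\gamma$ satisfies $\lim_{t\to0}\gamma(t)x\in O$. This persists when $\gamma$ is conjugated by its parabolic subgroup. That parabolic shares a maximal torus with $B$, so we may take $\gamma$ in $B$. Thus $\Lambda$ is covered by countably many sets $BZ$, where $\gamma$ is a cocharacter of $T$ and
$$Z=\{z\in\Lambda:\lim_{t\to0}\gamma(t)z\in O\}.$$

The form $\omega$ is $\gamma$-invariant. On the attracting variety of $\gamma$ it is therefore pulled back under the limit map. This map sends $Z$ into $O\cap\Lambda$, so $Z$ is isotropic. For $\xi\in\mathfrak b$, the form $\omega(\xi z,\cdot)=d(\mu,\xi)$ vanishes along $\Lambda$. Hence $BZ$ is isotropic too. Every component of $\Lambda$ meets one of these constructible sets densely. ∎

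## 4. Proof of Theorem 2

Let $p:\mu^{-1}(\mathfrak b)\to\mathfrak b/\mathfrak n=\mathfrak t$ be the natural map, and put $K=Rp_!\mathbb Q[\dim M]$. This complex is constructible and conic, so
$$R\Gamma(\mathfrak t,K)=K_0=R\Gamma_c(\Lambda_M)[\dim M].$$
The compact form of $T$ acts along the fibres of $p$. So each element of $H_1(T)$ defines a morphism $K\to K[-1]$. We call these the *sweep operators*.

**Step 1: local structure.** Let $\lambda$ be general in $\mathfrak a$. Put $\mathfrak s=\mathfrak a^\perp$, $L=Z_G(\lambda)$ and $B_L=B\cap L$. Over a small neighbourhood of $\lambda$ in $\mathfrak t$ we have $\mathfrak b=B\times^{B_L}\mathfrak b_L$, and $B/B_L$ is an affine space of dimension $\frac12\dim G/L$.

By (F3), near $\lambda$ the complex $K$ is the translate of $\bigoplus_xK_x$. Here $x$ runs over the closed orbits above $\lambda$, and $K_x$ is the complex of the slice $M_x$. By (3), $K_x$ is pulled back from a conic complex $K'_x$ on $\mathfrak s$.

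A component of the singular support of $K$ is the conormal variety of an irreducible subvariety $Z\subset\mathfrak t$. Choose $\lambda\in Z$ general in the smallest subspace $\mathfrak a$ containing $Z$. Local translation invariance along $\mathfrak a$ forces $Z=\mathfrak a$. So the singular support is a finite union of conormal bundles of subspaces.

**Step 2: a Morse function.** Apply Morse theory for sheaves [KS, §§5.4, 7.5] to the squared Hermitian distance from a very general point of $\mathfrak t$. On each subspace $\mathfrak a$ it has one critical point $\lambda$, a nondegenerate minimum. The point $\lambda$ is general in $\mathfrak a$, and the differential there is $-\operatorname{Re}(\xi,\cdot)$ with $\xi$ very general in $\mathfrak s$.

The Morse group is therefore the normal Morse group
$$\bigoplus_xR\Gamma_{\{\operatorname{Re}(\xi,\cdot)\le0\}}(K'_x)_0=\bigoplus_xR\Gamma_c(\{\operatorname{Re}(\xi,\cdot)\ge0\},K'_x).$$
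The two sides are the two usual expressions for a generic stalk of the Fourier–Sato transform [KS, §3.7].

**Step 3: the Morse group.** Write $\Phi(Z,\phi)=H_c^*(\{z\in Z:\operatorname{Re}\phi(z)\ge0\})$ and $\mu_\xi=(\mu_x,\xi)$. We must compute $\Phi(M'_x\cap\mu_x^{-1}(\mathfrak b_L),\mu_\xi)$.

We use the standard dimensional reduction principle. Suppose $Z$ is a bundle of affine spaces and $\phi$ is affine on the fibres. Then $\Phi$ is unchanged on restricting to the fibres where $\phi$ is constant, because a closed half-space has no compactly supported cohomology.

First consider the function $(\mu_x(y),\xi+\nu)$ on $M'_x\times\mathfrak n_L$. Reduction along $\nu$ imposes $\mu_x(y)\in\mathfrak b_L$. On the other hand, $\xi$ is regular in $\mathfrak l$, so $\exp\mathfrak n_L$ acts simply transitively on $\xi+\mathfrak n_L$. This action turns the function into $\mu_\xi(y)$. Comparing the two descriptions, the group we want is $\Phi(M'_x,\mu_\xi)$.

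Next use (2) for $M_x$, and reduce along $(\mathfrak r+\mathfrak a)^\perp$. Since $\xi\perp\mathfrak a$, this imposes $\operatorname{Ad}_g^{-1}\xi\in\mathfrak r$. As $\xi$ is general, the condition means $g^{-1}Sg\subset R$. If it can be met, then $G_x^\circ$ has full rank in $G[\mathfrak s]$, so $e_x=0$ and $R=G_x$. In all cases we are left with the restriction of $M'_x\to L/G_x$ to
$$C_x=(L/G_x)^S.$$
This is a finite union of $T$-orbits of dimension $\dim\mathfrak a$.

Over $C_x$, a generic cocharacter of $S$ splits the bundle with fibre $V_x$ into positive and negative parts. The function $\mu_\xi$ is a perfect pairing between them. A last reduction leaves a vector bundle over $C_x$, of total dimension $\frac12\dim M_x$, with the zero function.

Finally, $\bigsqcup_xC_x=M^S\cap\mu^{-1}(\lambda)$. So the Morse group lies in degrees $\le0$ and has Poincaré polynomial $\kappa_M(\mathfrak a)(1+t)^{\dim\mathfrak a}$, where $t$ records degree $-1$. All the reductions are $T$-equivariant. The compactly supported cohomology of a $T$-orbit is generated by its top class under the sweep operators. Hence the Morse group is generated by its degree 0 part.

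**Step 4: perfection.** By induction, suppose that the cohomology of $K$ on a sublevel set is generated in degree 0. The connecting map to the next Morse group vanishes in degree 0, because that group is zero in degree 1. It commutes up to sign with the sweep operators, so it vanishes identically. The cohomology on the next sublevel set is then an extension of two modules generated in degree 0, and is itself generated in degree 0. This proves the formula for $\lambda=0$.

For arbitrary $\lambda$, apply this to the slices in Step 1. By (F3) and (3), $\sum_x\kappa_{M_x}(\mathfrak a')$ equals $\kappa_M(\mathfrak a')$ if $\lambda\in\mathfrak a'$, and is zero otherwise. ∎

**Corollary 4.1.** Let $X$ be smooth, affine and spherical. For a $B$-orbit $O\subset X$, let $\mathfrak a_O$ be the span of the weights of its $B$-eigenfunctions. Then $\kappa_{T^*X}(\mathfrak a)=\#\{O:\mathfrak a_O=\mathfrak a\}$.

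*Proof.* By Luna's slice theorem, $X=G\times^HE$ for a module $E$ over a reductive group $H$. So $T^*X=M(G;H,0,E\oplus E^*)$ is a model. The part of $\Lambda^\lambda$ over $O$ is nonempty exactly when $\lambda\in\mathfrak a_O$, and is then irreducible of dimension $\dim X$. Compare with Theorem 2 and induct on $\dim\mathfrak a$. ∎

## 5. The graph of a model

Call a model *clean* if the following hold at every point $x$ with closed orbit:

* $G_x$ is connected;
* for every homomorphism $SL_2\to G_x$, the module $T_xM$ has even Dynkin index, where $\mathbb C^2$ has index 1.

Cleanness passes to slices and to components of $M^S$. For the latter, closed $G_S$-orbits lie in closed $G$-orbits [Lu], and centralizers of tori in connected groups are connected. In both cases the tangent space changes by a module of the form $E\oplus E^*$.

**Subquotients.** Let $M$ be clean, $q\in\mathcal K(\mathfrak s,\mathfrak a)$, and $\mathfrak p=(\mathfrak s+\mathfrak a)^\perp$. By (3), the slice of $M^S$ at $q(\lambda)$, for general $\lambda\in\mathfrak a$, has the form
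$$Z_G(\mathfrak s+\mathfrak a)\times^{SG[\mathfrak p]}(\mathfrak a\times Q_q).$$
Here $Q_q$ is a clean model for $SG[\mathfrak p]/S$, a group with Cartan subalgebra $\mathfrak p$. We call it the *subquotient* at $q$.

The sets $\mathcal K$ have restriction maps in both arguments, and $W$ permutes them. For $\mathfrak s_1\perp\mathfrak a_1$ in $\mathfrak p$,
$$\mathcal K_{Q_q}(\mathfrak s_1,\mathfrak a_1)=\text{the fibre over }q\text{ of }\ \mathcal K(\mathfrak s+\mathfrak s_1,\mathfrak a+\mathfrak a_1)\to\mathcal K(\mathfrak s,\mathfrak a). \tag{4}$$
Indeed, by (F2) a lift is the same as its germ at $\lambda$, and by (F3) germs are computed in the slice. The identification respects restrictions and the reflections in roots of $\mathfrak p$.

**Vertices.** The vertices of $\Gamma_M$ are the elements $k\in\mathcal K(\mathfrak s_k,\mathfrak a_k)$ with $\mathfrak s_k=\mathfrak a_k^\perp$. So $\kappa_M(\mathfrak a)$ counts the vertices with $\mathfrak a_k=\mathfrak a$.

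Suppose $G$ has rank one. Call a vertex *lower* if $\mathfrak a_k=0$ and *upper* otherwise. Lower vertices are $T$-fixed points. For full $M$, the number of upper vertices is the degree of $M/\!/G\to\mathfrak t/W$. Formula (1) and the bound $\dim M\le2b(\mathfrak t)$ give the following list, where $\Sigma$ is the Kostant slice.

| clean model | lower | upper | type |
|---|---|---|---|
| point | 1 | 0 | none |
| $G\times\Sigma$ | 0 | 1 | none |
| $T^*\mathbb C$, with $G$ a torus | 1 | 1 | I |
| $T^*(PGL_2/T)$ | 2 | 1 | A |
| $T^*\mathbb C^2$, with $G=SL_2$ | 1 | 2 | Y |

The other candidates are not clean. The module $\mathbb C^2$ has odd index, while $S^3\mathbb C^2$ and $T^*(SL_2/T)$ have nontrivial finite generic stabilizers. In types A and Y, the reflection exchanges the two vertices at the same level.

**Edges.** In any rank, draw an edge $k\to k'$ *along* a line $\ell\subset\mathfrak s_k$ if $\mathfrak a_{k'}=\mathfrak a_k+\ell$ and $k,k'$ have the same image in $\mathcal K(\mathfrak s_{k'},\mathfrak a_k)$.

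By (4), a vertex $k$ and a line $\ell$ in $\mathfrak s_k$ or $\mathfrak a_k$ determine a rank-one subquotient. Its type is the *type of $k$ along $\ell$*. Edges along root lines have type A or Y, and all others have type I. The graph of any $Q_q$ is a subgraph of $\Gamma_M$, containing all edges at its vertices along lines of $\mathfrak p$.

Give the types none, I, A, Y the values $0,1,2,2$. For a subspace $\mathfrak p$ of $\mathfrak s_k$ or of $\mathfrak a_k$, let $D(k,\mathfrak p)$ be the sum of these values over all lines in $\mathfrak p$.

The set $\mathcal K(\mathfrak s,0)$ is the set of components of $M^S$, or equivalently of $G_S$-orbits in $(G/H)^S$. These correspond to the $H$-conjugacy classes in $\mathfrak h$ that are $G$-conjugate to a given general element of $\mathfrak s$. Taking a Cartan subalgebra $\mathfrak t_H\subset\mathfrak t$ of $\mathfrak h$, we get
$$\mathcal K(\mathfrak s,0)=\{\text{morphisms }\mathfrak s\to\mathfrak t_H/W_H\text{ over }\mathfrak t/W\}. \tag{5}$$

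**Lemma 5.1.**

1. Every vertex satisfies $\frac12\dim M=D(k,\mathfrak s_k)+b(\mathfrak t)-b(\mathfrak s_k)$.
2. The sinks are the vertices with $\dim\mathfrak a_k=\dim M/\!/G$. For $\mathfrak a$ of this dimension, $\mathcal K(\mathfrak a^\perp,\mathfrak a)=\mathcal K(0,\mathfrak a)$.
3. The sources are the vertices with $\dim\mathfrak s_k=\operatorname{rk}H$. For $\mathfrak s$ of this dimension, $\mathcal K(\mathfrak s,\mathfrak s^\perp)=\mathcal K(\mathfrak s,0)$. Also, $e$ is principal in the centralizer of $\mathfrak t_H$.

The sinks form one $W$-orbit, and so do the sources.

*Proof.* (1) Let $Q$ be the subquotient at the image of $k$ in $\mathcal K(0,\mathfrak a_k)$. Then $k$ is an isolated torus-fixed point of $Q$. The weight spaces of $T_kQ$ on a line $\ell$ form the tangent space of the corresponding rank-one subquotient. So $\dim Q=2D(k,\mathfrak s_k)$. Now count dimensions in (F3).

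(2) Always $\dim\mathfrak a_k\le\dim M/\!/G$, so equality makes $k$ a sink. Conversely, if $k$ is a sink, then $Q$ is a point and equality holds.

Let $q\in\mathcal K(0,\mathfrak a)$ with $\dim\mathfrak a=\dim M/\!/G$. Then $Q_q$ has no nonconstant invariants. Its triple is zero, since $f\in U^H$. Its module $U$ is then zero, since it has a nondegenerate invariant quadratic form. So $Q_q$ is a representation without zero weight, and has exactly one torus-fixed point. This gives the bijection. Transitivity follows from (F2).

(3) Always $\dim\mathfrak s_k\le\operatorname{rk}H$. If $\dim\mathfrak s=\operatorname{rk}H$, the subquotient at any element of $\mathcal K(\mathfrak s,0)$ has trivial $H$. By the dimension bound, its nilpotent is principal and its $V$ is zero. It therefore has exactly one vertex. Transitivity follows from (5).

If $\dim\mathfrak s_k<\operatorname{rk}H$, consider the subquotient at the image of $k$ in $\mathcal K(\mathfrak s_k,0)$. It is full, and $k$ is one of its sinks. By the previous paragraph it has a vertex with $\mathfrak s\ne0$, which is not a sink. So some sink has an incoming edge, and by transitivity so does $k$. ∎

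Let $\Gamma_M^{\rm op}$ be obtained by reversing the edges and exchanging $\mathfrak a_k$ with $\mathfrak s_k$. This exchanges the types A and Y.

## 6. Rank two

**Lemma 6.1.** Let $M$ be clean and full, with $\operatorname{rk}G=2$. Put $n=n(\mathfrak t)$, and let $D$ be the value of $D(k,\mathfrak t)$ at a sink.

1. If $\operatorname{rk}H=1$, then $D=n+1-n(\mathfrak t_H^\perp)$.
2. If $\operatorname{rk}H=2$, then $D=n+2$, and both $\Gamma_M$ and $\Gamma_M^{\rm op}$ satisfy the following rule.

> **(R)** Let $k\to k'\to k''$ be a path whose second edge is along a root line $\ell'$. Let $\sigma$ be the multiset of types, other than none, of $k$ along all lines. The second edge has type A exactly when $\sigma=\mathrm{YII}$, or when $\sigma\ne\mathrm{AAY}$ and $k$ has type A along $\ell'$.

*Proof.* We repeatedly use two facts. The group $W$ is transitive on sinks. A reflection $s_\alpha$ moves a sink exactly when that sink has type Y along $\alpha$.

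(1) All edges have the same type, and their lines are the $W$-conjugates of $\mathfrak t_H$. If the type is not Y, there is only one sink.

Suppose $\mathfrak t_H$ is orthogonal to a root. For odd $n$, its conjugates are $n$ non-root lines, so $D=n$. For even $n$, they are $n/2$ root lines, and type A gives $D=n$. In type Y, the other class of reflections acts trivially. So there are two sinks, exchanged by every reflection of the first class, and again $D=n$.

Suppose $\mathfrak t_H$ is orthogonal to no root. Then $e=0$, and (1) gives $\dim V=2(\dim H-n)$.

* If $n=0$, then $D=1$.
* If $n=1$, there is one root line or there are two non-root lines, so $D=2$.
* If $n\ge2$, then $\mathfrak h=\mathfrak{sl}_2$ and $n\le3$. For $n=2$ we get $V=\mathbb C^2$, which violates the index condition.
* If $n=3$, then up to isogeny $M$ is $T^*(SL_3/SO_3)$ or $T^*(SL_3/SL_2)$. The first has a nontrivial finite generic stabilizer. The invariants of the second have degrees 1 and 2, so it has $(2\cdot3)/(1\cdot2)=3$ sinks. Each is moved by two reflections, so $D=4$.

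(2) Here $e=0$. Let $n_H$ be the number of positive roots of $H$. Then
$$\dim V=4+4n_H-2n.$$
The rank-one list restricts the weights of $V$. A non-root line carries at most one pair of opposite weights, of multiplicity one. A root line carries no weights, except that a root $\alpha$ of $H$ allows $\pm\alpha/2$, each of multiplicity two.

The assertions are immediate if $n=0$, or if $M$ is up to isogeny a product of rank-one models. The remaining possibilities are as follows, with letters referring to the table below.

* $n=1$. If $n_H=0$ we get (a). If $n_H=1$ we get (b) or $V=T^*S^2\mathbb C^2$.
* $n=2$. The case $n_H=0$ is a product, $n_H=1$ gives (c), and $n_H=2$ gives (d).
* $n=3$. If $n_H=1$ we get (e). The group $SL_3$ has no ten-dimensional symplectic module without zero weight.
* $n=4$. If $n_H=1$ we get (f) or $T^*(SO_5/SO_3\times SO_2)$. If $n_H=2$ we get (g). If $H=G$, then $V=(\mathbb C^4)^{\oplus3}$, which violates the multiplicity condition.
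* $n=6$. Only $T^*(G_2/SO_4)$ occurs. The group $SL_3$ has no suitable four-dimensional module, and every nonzero $G_2$-module has a zero weight.

The three unlettered cases have nontrivial finite generic stabilizers, so they are not clean. For $T^*S^2\mathbb C^2$, an orthogonal reflection of $\mathbb C^3$ fixes two generic vectors. The other two come from split symmetric spaces.

In the table, the columns for sources and sinks give their number and the types at one of them. Each middle vertex is recorded as (incoming type, outgoing type).

| | $n$ | $n_H$ | $V$ | sources | middle vertices | sinks |
|---|---|---|---|---|---|---|
| (a) | 1 | 0 | $T^*\mathbb C$ | 2: AI | (A,I), 2(I,I) | 1: III |
| (b) | 1 | 1 | $T^*(\mathbb C^2\oplus\mathbb C)$ | 1: III | (I,Y), 2(I,I) | 2: YI |
| (c) | 2 | 1 | $T^*\mathbb C^2$ | 2: AII | (A,Y), 4(I,I) | 2: YII |
| (d) | 2 | 2 | $(\mathbb C^3\oplus\mathbb C)\otimes\mathbb C^2$ | 1: YII | 2(Y,A), 2(I,I) | 1: AII |
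| (e) | 3 | 1 | $T^*\mathbb C$ | 3: AAI | 3(A,I), 3(I,Y) | 3: YYI |
| (f) | 4 | 1, long | $0$ | 4: AAA | 4(A,A), 2(A,Y) | 2: YYA |
| (g) | 4 | 2, long | $T^*\mathbb C^2$ | 2: AAY | 4(Y,Y), 2(A,Y) | 4: YYY |

The entries are computed as follows. The sources are $W/W_H$. At the base point, roots outside $H$ give type A, weights $\pm\alpha/2$ of $V$ give type Y, and the other weights of $V$ give type I. This determines the middle vertices and their incoming types.

The outgoing line at a middle vertex is perpendicular to the incoming line. If it is not a root line, the outgoing type is I. If it is $\mathbb C\alpha$, put $\|E\|=\sum_\chi|\langle\chi,\alpha^\vee\rangle|$, summed over the weights of $E$. By (F3) and the rank-one list, $\|TM\|-\|\mathfrak g\|$ equals 4 in type A and 0 in type Y. This number is constant on components of $M^{\alpha^\vee}$, so it can be evaluated at a source below the vertex. At the base point, $TM=(\mathfrak g/\mathfrak h)^{\oplus2}\oplus V$. This gives the outgoing types.

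On the sinks, $s_\alpha$ acts by one transposition for each middle vertex of outgoing type Y along $\alpha$. So there is one sink in (a) and (d). In (b), (c) and (f), the action factors through a group of order two. In (e) there are two or three sinks, sharing three I-edges equally, so there are three. In (g), a long reflection moves four sinks and a short one moves only two. The action is thus not free, and there are four sinks. Distributing the edges equally gives the last column.

In every row $D=n+2$, and (R) can be read from the table. Checking it for $\Gamma_M^{\rm op}$ needs three further observations about $\Gamma_M$.

* In (c), the Y-edges are along the root of $H$, and the A-edges are along the other root.
* In (e), a sink reached by an A-edge along $\beta$ and then an I-edge is fixed by $s_\beta$. So it has no edge along $\beta$.
* In (g), each sink has edges along both long root lines and exactly one short root line. The vertices (Y,Y) lie on the long lines. ∎

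**Proposition 6.2.** Let $M$ be clean, of any rank, and let $\Gamma$ be $\Gamma_M$ or $\Gamma_M^{\rm op}$.

1. Let $k\to k'$ be an edge along $\ell$, and let $\ell'\subset\mathfrak s_{k'}$. The type of $k'$ along $\ell'$ is determined by the root lines in $\mathfrak p=\ell+\ell'$ and the types of $k$ along lines in $\mathfrak p$. The rule is the same for all $\Gamma$.
2. For any vertex $k$ and any source $k_0$, we have $D(k,\mathfrak a_k)=b(\mathfrak a_k)-b(\mathfrak a_{k_0})$.

*Proof.* (1) Pass to the rank-two subquotient with Cartan subalgebra $\mathfrak p$ that contains the edge. There is an edge from $k'$ along $\ell'$ exactly when this subquotient is both full and pointed. This is equivalent to $D(k,\mathfrak p)=n(\mathfrak p)+2$: use Lemma 5.1(1) for $\Gamma_M$, and Lemma 6.1 for $\Gamma_M^{\rm op}$. If the edge exists, its type is I on a non-root line, and is given by (R) on a root line.

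(2) For $\Gamma_M^{\rm op}$ this follows from Lemma 5.1(1). For $\Gamma_M$, put $m(k,\mathfrak p)=D(k,\mathfrak p)-n(\mathfrak p)$. This is the sum of $m(k,\ell)$ over the lines $\ell\subset\mathfrak p$.

Let $k\to k'$ be an edge along $\ell$, so that $m(k',\ell)=1$. For each line $\ell'\subset\mathfrak a_k$, Lemma 6.1 gives
$$m(k',\ell+\ell')=1+m(k,\ell').$$
The planes through $\ell$ partition the other lines of $\mathfrak a_{k'}$. Summing gives $m(k',\mathfrak a_{k'})=1+m(k,\mathfrak a_k)$. At a source, $m(k_0,\mathfrak a_{k_0})=-n(\mathfrak a_{k_0})$. Induct along a path from a source. ∎

## 7. Duality is decided in codimension one

Let $M=M(G;H,e,V)$ be a clean model for $G$, and $N$ a clean model for $G^\vee$. The two groups have the same root lines in $\mathfrak t$. Call $(M,N)$ *matched* if the following two conditions hold.

**(M1)** There is an isomorphism $N/\!/G^\vee\cong\mathfrak t_H/W_H$ over $\mathfrak t/W$.

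By (5), this identifies $\mathcal K_M(\mathfrak s,0)$ with $\mathcal K_N(0,\mathfrak s)$. For $\mathfrak s\subset\mathfrak t_H$, the natural map $\mathfrak s\to\mathfrak t_H/W_H$ thus defines subquotients $P_{\mathfrak s}$ of $M$ and $Q_{\mathfrak s}$ of $N$.

**(M2)** For every hyperplane $\mathfrak s\subset\mathfrak t_H$, the model $P_{\mathfrak s}$ is full if and only if $Q_{\mathfrak s}$ is pointed.

**Theorem 4.** If $(M,N)$ is matched, then $\kappa_M(\mathfrak a)=\kappa_N(\mathfrak a^\perp)$ for all $\mathfrak a$. In particular, $\#\operatorname{Irr}\Lambda_M=\#\operatorname{Irr}\Lambda_N$.

*Proof.* By (M1) and Lemma 5.1, the sources of $\Gamma_M$ and $\Gamma_N^{\rm op}$ are identified, compatibly with $W$ and with their subspaces. Let $k_0$ be the source given by the quotient map $\mathfrak t_H\to\mathfrak t_H/W_H$.

Take a line $\ell\subset\mathfrak t_H$, and put $\mathfrak s=\mathfrak t_H\cap\ell^\perp$. By Lemma 5.1, $k_0$ has an edge along $\ell$ in $\Gamma_M$ exactly when $P_{\mathfrak s}$ is full. It has one in $\Gamma_N^{\rm op}$ exactly when $Q_{\mathfrak s}$ is pointed. In either graph, an outgoing edge along a root $\alpha$ has type Y exactly when $s_\alpha$ fixes its initial vertex. So by (M2), corresponding sources have the same types along all lines.

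In either graph, give an edge $k\to k'$ the weight $c/D(k',\mathfrak a_{k'})$, where $c=2$ in type Y and $c=1$ otherwise. The incoming weights at each non-source sum to 1. Weight a path by the product of its edge weights. By induction, the paths from sources to any given vertex have total weight 1. Therefore
$$\#\{k:\mathfrak a_k=\mathfrak a\}=\sum\operatorname{weight}(k_0\to\dots\to k_j),$$
where the sum is over all paths from a source with $\mathfrak a_{k_j}=\mathfrak a$.

Group these paths by their source and their sequence of lines. By Proposition 6.2(1), these data determine all the successive types, in the same way in both graphs. They therefore determine the number of paths. By Proposition 6.2(2), they also determine the weights. So the two sums agree. ∎

## 8. Proof of Theorem 3

Write $X=G\times^HE$, so that $M=T^*X=M(G;H,0,E\oplus E^*)$. We show that $M$ and its S-dual $N$ are clean and matched. Theorem 3 then follows from Theorems 2 and 4 and Corollary 4.1.

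**Lemma 8.1.** Let $M$ be a model with connected generic stabilizer and smooth quotient $M/\!/G$. Suppose that, outside a subset of codimension two in $M/\!/G$, every fibre of $M\to M/\!/G$ contains a point where this map is smooth. Then all stabilizers of closed orbits are connected.

*Proof.* Let $M_x$ be a slice, and let $\hat M_x=M(L;G_x^\circ,e_x,V_x)$ be its étale cover with group $\pi_0(G_x)$. Consider the finite quotient map $\hat M_x/\!/L\to M_x/\!/L$.

Over a general point of a branch divisor, $M_x\to M_x/\!/L$ would be nowhere smooth. Such a divisor is conical, so this contradicts the hypothesis by (F3). By purity of the branch locus, the finite map is étale. The vertex of the cone has one preimage, so the map is an isomorphism.

By (F1), $\pi_0(G_x)$ now acts trivially on $\mathbb C(\hat M_x)^L$, and so preserves general $L$-orbits. Hence $G_x=G_x^\circ G_y$ for general $y$ in the fibre of $M_x\to L/G_x$. Since $G_y$ is connected, so is $G_x$. ∎

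Hyperspherical varieties have connected generic stabilizers by definition. For $T^*X$, the quotient is smooth and the quotient map is smooth in codimension one, by a theorem of Knop (see [Lo3, §1]). The index condition holds on any cotangent bundle. So $M$ is clean, and $H$ is connected.

**The S-dual.** By definition, $N=\operatorname{Spec}H^*_{G[[z]]}(\mathrm{Gr}_G,\mathcal A_X\otimes^!\mathcal A_R)$. Here $\mathcal A_X$ is the ring object of $X$ and $\mathcal A_R$ is the regular sheaf [Na, §3].

Thus $\mathbb C[N]$ is the cohomology of the image of $\mathcal A_X$ under derived Satake [BFN2, Lemma 5.13], up to a Chevalley twist that affects nothing below. Derived Satake takes the costalk at the unit to $G^\vee$-invariants. It takes equivariant cohomology, monoidally, to restriction to the Kostant slice $\Sigma$ [BF]. This gives two standard facts.

* **(S1)** $\mathbb C[N]^{G^\vee}=H_G^*(X)=\mathbb C[\mathfrak t_H]^{W_H}$ as $\mathbb C[\mathfrak t]^W$-algebras. This is (M1).
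* **(S2)** Over $\mathfrak t_H/W_H$, the variety $\mu_N^{-1}(\Sigma)$ is the Coulomb branch of the stack $X/G=E/H$, that is, $\mathcal M_C(H,E)$.

We also use the following results from [BFN1, §§4, 5 and Lemma 6.9].

* **(S3)** There is a morphism $\mathcal M_C(H,0)\to\mathcal M_C(H,E)$ over $\mathfrak t_H/W_H$. Its source is the regular centralizer group scheme, so its target has a section.
* **(S4)** The fibre of $\mathcal M_C(H,E)$ over $\lambda\in\mathfrak t_H$ is the corresponding fibre for $(Z_H(\lambda),E^\lambda)$. Coulomb branches respect products. For $(\mathbb C^*,0)$ one gets $T^*\mathbb C^*$. For $\mathbb C^*$ with one nonzero weight one gets $xy=\delta^m$ with $m\ge1$. For $(SL_2,0)$ and $(SL_2,\mathbb C^2)$ one gets $x^2=\delta y^2+y$ and $x^2=\delta y^2-1$. In each case $\delta$ is the coordinate on the base.

By (S2) and (S3), the map $N\to N/\!/G^\vee$ has a section, so Lemma 8.1 applies. Anomaly-freeness says that the equivariant class $c_2(TN)$ is congruent modulo 2 to the square of an integral class [BZSV, §5.1]. Restricting to $BSL_2$, where $H^2=0$, gives the index condition. So $N$ is clean.

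**Verification of (M2).** Fix a hyperplane $\mathfrak s\subset\mathfrak t_H$ and a general $\lambda\in\mathfrak s$. Put
$$\ell=\mathfrak t_H\cap\mathfrak s^\perp,\qquad u=n(\mathfrak s^\perp),\qquad v=\dim E^S,\qquad \bar H=Z_H(S)/S,$$
and write $P=P_{\mathfrak s}$, $Q=Q_{\mathfrak s}$. The group $\bar H$ has rank one, so its dimension is 1 or 3. Formula (1) and the dimension bound give
$$u+v\le\dim\bar H,\quad\text{with equality exactly when $P$ is full.}$$
The $\bar H$-module $E^S$ has no zero weight. So $v\in\{0,2\}$ if $\dim\bar H=3$.

Since $e=0$, Lemma 5.1(3) shows that $\mathfrak t_H^\perp$ contains no root. The model $Q$ has a distinguished sink $k$ with $\mathfrak a_k=\ell$ and $\mathfrak s_k=\mathfrak t_H^\perp$. Lemma 5.1(1) gives $\dim Q=2u+2$.

Let $F$ be the fibre of $\mu_N^{-1}(\Sigma)\to\mathfrak t_H/W_H$ over $\lambda$. By (F3), $F$ is the moment fibre over a principal nilpotent in the corresponding slice of $N$. It can also be computed by (S4).

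*Case 1: $u=0$.* The slice is a model for a torus. If $Q$ is not pointed, $F$ is a torus. If $Q$ is pointed, then $Q=T^*\mathbb C$, and $F$ has two irreducible components. By (S4), $F$ has two components exactly when $v=1$, that is, when $P$ is full.

*Case 2: $u=1$ and $\dim\bar H=3$.* Now $\ell$ is a root line, and its reflection lies in $W_H$, so it fixes $k$. The torus with Lie algebra $\mathfrak t_H^\perp$ has a four-dimensional fixed component in $Q$, so it acts trivially. Thus $Q$ is a rank-one model, either of the form (group)$\times\Sigma$ or of type A.

The quotient of $Z_{G^\vee}(\lambda)$ by that torus has the root datum dual to that of $Z_H(\lambda)$. Type A requires its derived group to be $PGL_2$, which means $Z_H(\lambda)=SL_2\times S$. The condition $v=2$ requires the same decomposition. So if the decomposition fails, $P$ is not full and $Q$ is not pointed.

Suppose it holds. For $Q=PGL_2\times\Sigma$, the fibre $F$ is irreducible. In type A it has two components, one for each $T$-orbit of nonzero nilpotents in $\mathfrak t^\perp\subset\mathfrak{pgl}_2$. By (S4), it has two components exactly when $v=2$, that is, when $P$ is full.

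*Case 3: $u=2$.* Then $\dim\bar H=3$ and $v=0$, so $P$ is not full. The roots in $\mathfrak s^\perp$ form $A_1\times A_1$. The line $\ell$ lies in their span and is orthogonal to neither, so its Weyl conjugates are two non-root lines. If $Q$ were pointed, all edges at a source would be along these lines. Lemma 5.1(1) would then give $3=\frac12\dim Q\le2$. So $Q$ is not pointed.

*Case 4: $u=\dim\bar H$.* Then $P$ is full and $u$ is odd. Suppose $Q$ is not pointed, and let $(H',e',V')$ be its data. Then $k$ is a source, so we may take $\mathfrak t_H^\perp$ as a Cartan subalgebra of $\mathfrak h'$.

If $\ell$ is not a root line, then $e'=0$, and (1) gives $2u+\dim V'=4n_{H'}$. Each root of $H'$ is the restriction of at least two ambient roots, since otherwise $\mathfrak t_H^\perp$ would contain an ambient coroot. So $2u\ge4n_{H'}$. This forces $u=2n_{H'}$, contradicting that $u$ is odd.

If $\ell$ is a root line and $u=1$, then $\bar H$ is a torus. By (M1), the reflection along $\ell$ moves $k$. So $k$ has an incoming edge of type Y, a contradiction.

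If $\ell$ is a root line and $u=3$, the root system is $A_2$, since no root is orthogonal to $\ell$. By Lemma 5.1(3), $e'$ is a root vector, so $H'$ is a torus. Formula (1) then gives $\dim Q\ge10$, whereas $\dim Q=8$.

So $Q$ is pointed. These cases are exhaustive, and (M2) holds. ∎

## References

* [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, arXiv:0707.3799.
* [BFN1] A. Braverman, M. Finkelberg, H. Nakajima, *Towards a mathematical definition of Coulomb branches of 3-dimensional N=4 gauge theories, II*, arXiv:1601.03586.
* [BFN2] A. Braverman, M. Finkelberg, H. Nakajima, *Ring objects in the equivariant derived Satake category arising from Coulomb branches*, arXiv:1706.02112.
* [BFT] A. Braverman, M. Finkelberg, R. Travkin, *Relative Langlands duality and Koszul duality*, arXiv:2604.14085.
* [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.
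* [CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
* [FGT] M. Finkelberg, V. Ginzburg, R. Travkin, *Lagrangian subvarieties of hyperspherical varieties*, arXiv:2310.19770.
* [GG] W. L. Gan, V. Ginzburg, *Quantization of Slodowy slices*, Int. Math. Res. Not. (2002).
* [KaSh] G. Kapon, G. Shtotland, *On representations of Weyl groups attached to spherical varieties*, arXiv:2607.24108.
* [Kn] F. Knop, *On the set of orbits for a Borel subgroup*, Comment. Math. Helv. 70 (1995).
* [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
* [Lo1] I. Losev, *Symplectic slices for actions of reductive groups*, Sb. Math. 197 (2006).
* [Lo2] I. Losev, *Algebraic Hamiltonian actions*, arXiv:math/0601023.
* [Lo3] I. Losev, *On fibers of algebraic invariant moment maps*, arXiv:math/0703296.
* [Lu] D. Luna, *Adhérences d'orbite et invariants*, Invent. Math. 29 (1975).
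* [Na] H. Nakajima, *S-dual of Hamiltonian G spaces and relative Langlands duality*, arXiv:2409.06303.
* [Sh] G. Shtotland, *Relative Kazhdan Lusztig isomorphism for $GL_{2n}/Sp_{2n}$*, arXiv:2601.22846.
* [TZ] D. Timashev, V. Zhgoon, *Hamiltonian actions on symplectic varieties with invariant Lagrangian subvarieties*, arXiv:1109.5239.
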